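\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,algorithm,algpseudocode}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\EOL}{\textsc{End-of-Line}}
\newcommand{\tr}{^{\mathsf T}}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\pay}{pay}

\title{The Coefficient Is Two: Matching Bounds for\\ Multiplayer Approximate Nash Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $m$-player games with payoffs in $[0,1]$, the classical polynomial-time guarantee for approximate Nash equilibria is $1-1/m$. Tang, Ding and Fang recently improved it to $1-\sigma/m$ for every $\sigma<\sigma_\star\approx1.5867$ and sufficiently large $m$. We show that the optimal coefficient is $2$, assuming that \EOL\ cannot be solved in time $2^{O(\sqrt n\log n)}$, which is much weaker than the exponential time hypothesis for $\mathsf{PPAD}$. First, we give an unconditional polynomial-time algorithm with error $1-2/(m+7)$ for every $m$. Second, we prove that under this assumption no polynomial-time algorithm achieves any error below $1-2/m$, for any fixed $m\ge3$. The two bounds differ by less than $14/m^2$. The algorithm solves one covering linear program per round. The lower bound is built on a three-player contest that always has a loser, although each player can almost surely avoid losing unless the opponents' strategies reveal a solution of \EOL.
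\end{abstract}

\section{Introduction}

Finding a Nash equilibrium is $\mathsf{PPAD}$-complete already for two players~\cite{CDT09,DGP09}. A standard relaxation asks for an $\varepsilon$-approximate equilibrium, in which no unilateral deviation gains more than $\varepsilon$ when payoffs lie in $[0,1]$. For fixed $\varepsilon$ and a fixed number of players, one can be found in quasipolynomial time~\cite{LMM03}. Rubinstein~\cite{Rub16} showed that quasipolynomial time is necessary for some small constant $\varepsilon$, under the exponential time hypothesis for $\mathsf{PPAD}$ (PPAD-ETH)~\cite{BPR16}. Polynomial-time algorithms should therefore be expected to stop at some positive error.

For two players, the linear-programming descent of Tsaknakis and Spirakis~\cite{TS08} reaches error $0.3393$. Its refinements reach $1/3$~\cite{DFM23} and, recently, about $0.31$~\cite{LL26}. For three players, Li, Li and Deng~\cite{LLD26} reach $1/2$. Each of these holds up to an arbitrarily small additive constant.

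For general $m$, Briest, Goldberg and R\"oglin~\cite{BGR08} and H\'emon, de Rougemont and Santha~\cite{HRS08} obtained $1-1/m$ by adding players one at a time. Starting that recursion from the three-player algorithm gives essentially $1-1/(m-1)$. Tang, Ding and Fang~\cite{TDF26} were the first to change the leading coefficient. By alternating descent steps with repairs that reuse earlier dual solutions, they achieve $1-\sigma/m$ for each $\sigma<\sigma_\star\approx1.5867$, once $m$ exceeds a threshold $m_0(\sigma)>10^7$.

In the other direction, Deng, Li, Wang and Zhang~\cite{DLWZ26} proved that, under PPAD-ETH, every fixed $\varepsilon<1$ is out of reach for some constant number of players. Their argument uses concentration across the players and carries an error term of order $m^{-1/2}$. These results leave the following question open.

\begin{quote}
\emph{What is the largest $\sigma$ for which error $1-(\sigma-o(1))/m$ is achievable in polynomial time? Is it even finite?}
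\end{quote}

\subsection{Our Results}

Games are given by explicit rational payoff tables of total bit length $B$. All algorithms are deterministic.

\begin{theorem}[Algorithm]\label{thm:alg}
For every $m$, a rational $\bigl(1-\frac{2}{m+7}\bigr)$-approximate Nash equilibrium of an $m$-player game with payoffs in $[0,1]$ can be computed in time $B^{O(1)}$. The exponent is an absolute constant.
\end{theorem}

This improves on all the guarantees above for every $m\ge10$.

\begin{theorem}[Reduction]\label{thm:hard}
Fix $m\ge3$ and $\varepsilon<1-2/m$. Given an \EOL\ instance of size $n$, one can construct an $m$-player game with payoffs in $[0,1]$ in time $2^{O(\sqrt n\log n)}$. From any $\varepsilon$-approximate Nash equilibrium of this game, one can recover a solution of the instance in time $2^{O(\sqrt n\log n)}$ times a polynomial in the length of the equilibrium.
\end{theorem}

\begin{corollary}[The Optimal Coefficient]\label{cor:main}
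Let $\varepsilon_m$ be the infimum of the errors achievable in polynomial time for $m$ players. Unless \EOL\ can be solved in time $2^{O(\sqrt n\log n)}$,
\[
1-\frac2m\ \le\ \varepsilon_m\ \le\ 1-\frac2{m+7}\qquad\text{for every }m\ge3,
\]
and hence $m(1-\varepsilon_m)\to2$. Under PPAD-ETH, no fixed error below $1-2/m$ is achievable in time $B^{O((\log B)^{1-\xi})}$ for any $\xi>0$.
\end{corollary}

Here PPAD-ETH is the statement that \EOL\ requires time $2^{\widetilde\Omega(n)}$. As noted in~\cite{DLWZ26}, the recently announced subexponential algorithms for 3-SAT save polylogarithmic factors in the exponent, and so do not contradict it. The lower bound is informative even for few players: it excludes every error below $1/3$ for three players and below $1/2$ for four. Our reduction starts from \EOL, whereas that of~\cite{DLWZ26} starts from an arbitrary game, so Theorem~\ref{thm:hard} does not subsume their reduction.

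\subsection{Overview of Our Techniques}

\paragraph{Responding or Blocking.}
Let the players revise their strategies at random times. The last player to move has best-responded, which gives the bound $1-1/m$. The second-to-last player is also well off if her response withstands one further move. If no such response exists, then by LP duality there is a move that makes all her deviations unprofitable. A single covering LP buys each player the cheaper of these two remedies. We take from~\cite{TDF26} the repeated use of dual solutions in the manner of~\cite{TS08}, the accounting by events with few changed players, and a final correction sweep. The covering LP removes the need for their history weights and potential function.

\paragraph{A Contest with One Loser.}
We construct a game whose payoffs sum to at most $2$ and in which, unless a solution can be decoded, every player has a deviation worth almost $1$. Comparisons of this kind appear in~\cite{FNS07,BGR08,HRS08,DLWZ26}. It suffices to design a contest for three players and to run it on every triple. One round of the contest is a zero-sum imitation game for a Lipschitz map whose approximate fixed points reveal a solution. The map uses the forward and backward layers of Hirsch, Papadimitriou and Vavasis~\cite{HPV89}, and a retraction in the spirit of Lin and Sternfeld~\cite{LS85}. Against two independent opponents, a deviator has a constant expected advantage.

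\paragraph{Repetition without Collusion.}
To turn that advantage into a near-certain win, we repeat the round and let the players observe past plays. Full observation would make the strategy tables too large. Partial observation might let the two opponents exchange information that the deviator misses, which would destroy their independence. We therefore let a player recognize only vertices that appear on a list of her own, with a list size drawn at random from a rapidly growing sequence. With high probability, the deviator recognizes everything that the opponents recognize in each other's plays. They then remain independent given her observations.

\paragraph{Views and Refutations.}
Following Rubinstein~\cite{Rub16}, we pass to a version of \EOL\ whose steps change one bit, encode its vertices by a linear code, and let an action hold only about $\sqrt n$ symbols of a codeword. This is a form of birthday repetition~\cite{AIM14,BPR16}, and we force the sampled positions to be spread out with a variant of Alth\"ofer's gadget~\cite{Alt94}. We need no holographic proofs. An opponent who often plays an invalid codeword is exposed by the deviator, who points to a violated constraint.

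\paragraph{Organization of the Paper.}
Section~\ref{sec:pre} fixes notation and states the tools we cite. Sections~\ref{sec:algo} and~\ref{sec:analysis} present the algorithm and prove Theorem~\ref{thm:alg}. Section~\ref{sec:reduction} describes the reduction and derives Theorem~\ref{thm:hard} from its main lemmas, which are proved in Section~\ref{sec:proofs}.

\section{Problem Setup and Preliminaries}\label{sec:pre}

Player $i\in[m]$ has a finite action set $A_i$ and a payoff function $u_i$ with values in $[0,1]$, extended multilinearly to mixed profiles $x=(x_1,\dots,x_m)$. We write $x[j\leftarrow y]$ for $x$ with its $j$th strategy replaced by $y$. For a pure or mixed action $a$ of player $i$, set
\[
\ell_{i,a}(x)=1-u_i(x[i\leftarrow a]),\qquad
q_i(x)=u_i(x)+\min_{a\in A_i}\ell_{i,a}(x),\qquad
\Reg(x)=1-\min_iq_i(x).
\]
Thus $1-q_i(x)$ is player $i$'s regret, and $x$ is an $\varepsilon$-approximate Nash equilibrium exactly when $\Reg(x)\le\varepsilon$.

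\begin{lemma}[Forward Correction~\cite{TDF26}]\label{lem:correct}
Given a profile $x$ and a rational $q>0$, let $d_i=(q-q_i(x))_+$. One can compute in polynomial time a profile $x'$ with $q_i(x')\ge q/(1+\sum_jd_j)$ for all $i$.
\end{lemma}

\begin{proof}
Put $D_i=1+\sum_{j\le i}d_j$. For $i=1,\dots,m$, mix a current best response into player $i$'s strategy with probability $d_i/D_i$. Each function $u_j+\ell_{j,a}$ is nonnegative and multilinear, so step $i$ multiplies every $q_j$ by at least $D_{i-1}/D_i$. It also adds $d_i/D_i$ to this lower bound on $q_i$. Hence $q_i\ge q/D_i$ after step $i$, and $q_i\ge q/D_m$ at the end.
\end{proof}

An \EOL\ instance consists of circuits $S,P:\{0,1\}^d\to\{0,1\}^d$ of total description length $n$, with $P(0)=0\ne S(0)$. A solution is an $x$ with $P(S(x))\ne x$ or $S(P(x))\ne x\ne0$. The reduction uses two published results.

\begin{theorem}[Explicit Expanders; see~{\cite[Section~8]{HLW06}}]\label{thm:expander}
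For every $\lambda>0$ and every perfect square $t$, one can construct in time polynomial in $t$ a regular multigraph on $t$ vertices, of degree depending only on $\lambda$, whose nontrivial normalized eigenvalues have absolute value at most $\lambda$.
\end{theorem}

Let $\Gamma(\alpha)$ be the set of neighbors of $\alpha$. Applying the spectral bound to the indicator of the complement of a set $A$ gives
\begin{equation}\label{eq:hit}
|A|\le0.99t\quad\Longrightarrow\quad|\{\alpha:\Gamma(\alpha)\subseteq A\}|\le100\lambda^2t.
\end{equation}

\begin{theorem}[Polishchuk--Spielman~\cite{PS94}]\label{thm:ps}
Let $\F$ be a field of size $t$, and let $R_i,C_i$ $(i\in\F)$ be univariate polynomials of degree at most $d$. Suppose that $R_i(i')\ne C_{i'}(i)$ for less than a $\delta^2$ fraction of the pairs $(i,i')$, where $t>2\delta t+2d$. Then some polynomial $Q$ of degree at most $d$ in each variable satisfies $Q(i,i')=R_i(i')=C_{i'}(i)$ for all but a $2\delta^2$ fraction of the pairs.
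\end{theorem}

\section{The Respond-or-Block Algorithm}\label{sec:algo}

The rounds count down from $R$ to $1$. The parameters are
\[
\eta=\frac1{2m+16},\qquad R=\eta^{-2},\qquad \xi=\frac{\eta}{mR},\qquad
\tau_r=\eta r,\qquad c_r=1+\tau_r .
\]

\begin{algorithm}[ht]
\caption{Respond or Block}\label{alg:main}
\begin{algorithmic}[1]
\State Let $x^{(R)}$ be any pure profile.
\For{$r=R,R-1,\dots,1$}
\State Compute $w,z,b$ from $x^{(r)}$ by Lemma~\ref{lem:lp}.
\State Form $\hat x$ by~\eqref{eq:update} and round it to $x^{(r-1)}$.
\EndFor
\State Apply Lemma~\ref{lem:correct} to $x^{(0)}$ with $q=2(1-\eta)^2/m$ and return the result.
\end{algorithmic}
\end{algorithm}

\subsection{The Covering LP}

In round $r$, with $x=x^{(r)}$, we minimize $\sum_iw_i+\sum_{j}\sum_{y\in A_j}z_{j,y}$ over $w,z\ge0$, subject to
\begin{equation}\label{eq:lp}
c_rw_i+\sum_{j,y}z_{j,y}\,\ell_{i,a}(x[j\leftarrow y])\ \ge\ c_r
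\qquad\text{for all }i\text{ and }a\in A_i .
\end{equation}

\begin{lemma}[Robust Responses]\label{lem:lp}
One can compute in polynomial time $w\in[0,1]^m$ and $z\ge0$ satisfying~\eqref{eq:lp} and $\sum_iw_i+\sum_{j,y}z_{j,y}=m$, together with mixed actions $b_i$ such that
\begin{equation}\label{eq:robust}
\sum_iw_i\,\ell_{i,b_i}(x[j\leftarrow y])\le c_r
\qquad\text{for every player $j$ and every mixed action $y$.}
\end{equation}
\end{lemma}

\begin{proof}
The point $w=1$, $z=0$ is feasible. So an optimal solution has value at most $m$, and it has $w_i\le1$. An optimal dual solution $\lambda\ge0$ satisfies $c_r\sum_a\lambda_{i,a}\le1$ for all $i$, and $\sum_{i,a}\lambda_{i,a}\ell_{i,a}(x[j\leftarrow y])\le1$ for all $j$ and pure $y$. If $w_i>0$, complementary slackness makes $b_i=(c_r\lambda_{i,a})_a$ a probability vector. Otherwise choose $b_i$ arbitrarily. This gives~\eqref{eq:robust} for pure $y$, and hence for mixed $y$. Finally, increase one $z_{j,y}$ until the total is $m$.
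\end{proof}

\subsection{Moves and the Update}

A \emph{move} $\pi$ has an owner $j(\pi)$, a mixed action $y(\pi)$ and odds $o(\pi)$. Round $r$ has a \emph{response move} $(i,b_i,\eta w_i/m)$ for every player $i$, and a \emph{blocking move} $(j,y,\eta z_{j,y}/m)$ for every $j$ and $y\in A_j$. Their odds sum to $\eta$. With $Z_j$ the total odds of the moves owned by $j$, set
\begin{equation}\label{eq:update}
\hat x_j=\frac{1}{1+Z_j}\Bigl(x^{(r)}_j+\sum_{\pi:\,j(\pi)=j}o(\pi)\,y(\pi)\Bigr).
\end{equation}
To obtain $x^{(r-1)}_j$, round each entry of $(1-\xi)\hat x_j$ up to a multiple of $\xi/|A_j|$, and put the remaining mass on any action. Then $x_j^{(r-1)}$ is a probability vector and $x^{(r-1)}_j\ge(1-\xi)\hat x_j$.

\section{Analysis of the Algorithm}\label{sec:analysis}

\subsection{Events with at Most Two Moves}

A pure profile can be sampled from $x^{(0)}$ as follows. Independently in each round, each player $j$ stays put with probability $(1-\xi)/(1+Z_j)$, makes her move $\pi$ with probability $(1-\xi)o(\pi)/(1+Z_j)$, and makes a rounding move with probability $\xi$. Her final action is drawn from her last move, or from $x_j^{(R)}$ if she never moves.

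Let $\Pi$ be a set of response or blocking moves from rounds $r,\dots,1$, with distinct owners. The event that the moves made in these rounds are exactly $\Pi$ has probability at least
\begin{equation}\label{eq:event}
(1-\xi)^{mr}e^{-\eta r}\prod_{\pi\in\Pi}o(\pi)\ \ge\ (1-\eta)\,e^{-\tau_r}\prod_{\pi\in\Pi}o(\pi).
\end{equation}
Conditional on this event, the final profile has the law of $x^{(r)}$ with the moves of $\Pi$ substituted.

\begin{proposition}[Total Deficit]\label{prop:deficit}
There are $d_i\ge0$ with $\sum_id_i\le(6+2\eta)/m$ such that $q_i(x^{(0)})\ge2(1-\eta)^2/m-d_i$ for every $i$.
\end{proposition}

\begin{proof}
Write $\nu_r=(1-\eta)\eta e^{-\tau_r}/m$, and mark the data of round $r$ with a superscript.

\emph{Blocking moves.} Take $\Pi=\{\pi\}$, where $\pi$ is a blocking move of round $r$. These events are disjoint over all $(r,\pi)$, because $r$ is the last round in which anyone moves. Since $\ell_{i,a}\ge0$, inequalities~\eqref{eq:event} and~\eqref{eq:lp} give, for every $a\in A_i$,
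\begin{equation}\label{eq:block}
\ell_{i,a}(x^{(0)})\ge\sum_r\nu_rc_r\bigl(1-w_i^{(r)}\bigr).
\end{equation}

\emph{Response moves.} Now let $\Pi$ consist of player $i$'s response move of round $r$ and at most one move of another player from rounds $r,\dots,1$. For fixed $i$ these events are disjoint, because $r$ is the round of her last move. The moves of rounds $r,\dots,1$ have total odds $\tau_r$. Since $u_i\ge0$, we obtain
\begin{equation}\label{eq:respond}
u_i(x^{(0)})\ge\sum_r\nu_rw_i^{(r)}\bigl(c_r-\Delta_i^{(r)}\bigr).
\end{equation}
Here, with $b_i=b_i^{(r)}$ and with $\pi$ ranging over the moves of those rounds,
\[
\Delta_i^{(r)}=\ell_{i,b_i}(x^{(r)})
+\sum_{\pi:\,j(\pi)\ne i}o(\pi)\,\ell_{i,b_i}\bigl(x^{(r)}[j(\pi)\leftarrow y(\pi)]\bigr)
+\sum_{\pi:\,j(\pi)=i}o(\pi).
\]
Inequality~\eqref{eq:robust} applies to each of these replacements, including the trivial one. Together with $w_i^{(r)}\le1$, it gives
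\[
\sum_iw_i^{(r)}\Delta_i^{(r)}\le c_r+\tau_rc_r+\tau_r=1+3\tau_r+\tau_r^2 .
\]

\emph{Summation.} Adding~\eqref{eq:block} and~\eqref{eq:respond} gives $q_i(x^{(0)})\ge\sum_r\nu_rc_r-d_i$, where $d_i=\sum_r\nu_rw_i^{(r)}\Delta_i^{(r)}$. The function $(1+\tau)e^{-\tau}$ is decreasing and has integral $2$ over $[0,\infty)$. As $1/\eta\ge18$,
\[
\eta\sum_{r=1}^R(1+\tau_r)e^{-\tau_r}\ge2-\eta-(2+1/\eta)e^{-1/\eta}\ge2-2\eta .
\]
Thus $\sum_r\nu_rc_r\ge2(1-\eta)^2/m$. The function $(1+3\tau+\tau^2)e^{-\tau}$ is unimodal, with integral $6$ and maximum $5/e<2$. Thus $\sum_id_i\le(6+2\eta)/m$.
\end{proof}

\subsection{Combination of the Guarantees}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
By Proposition~\ref{prop:deficit} and Lemma~\ref{lem:correct}, the output $x'$ satisfies
\[
\min_iq_i(x')\ge\frac{2(1-\eta)^2}{m+6+2\eta}\ge\frac{2(1-2\eta)}{m+6+2\eta}=\frac2{m+7},
\]
where the equality uses $2\eta(m+8)=1$. The entries of $x_j^{(r)}$ are multiples of $\xi/|A_j|$. So each of the $R=O(m^2)$ linear programs has bit length bounded by one fixed polynomial in $B$.
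\end{proof}

\section{The Hardness Reduction}\label{sec:reduction}

Lemmas~\ref{lem:graph}, \ref{lem:map}, \ref{lem:round} and~\ref{lem:agree} and Proposition~\ref{prop:response} are proved in Section~\ref{sec:proofs}.

\subsection{A Line with One-Bit Steps}

The first step is a variant of Rubinstein's local \EOL\ problem~\cite{Rub16}.

\begin{lemma}[Local Graph]\label{lem:graph}
From an \EOL\ instance of size $n$, one can compute in polynomial time integers $D,T=O(n)$ with $T\ge4$, and for each $\tau\in\mathbb Z_T$ a cell $\iota(\tau)\in[D]$ and a system $\Phi_\tau$ of constraints, each on at most three of $D$ Boolean cells, with the following property.

Let $V$ be the set of pairs $(\tau,z)$ such that $z\in\{0,1\}^D$ satisfies $\Phi_\tau$. Join $(\tau,z)\to(\tau+1,z')$ when $z$ and $z'$ coincide outside $\iota(\tau)$. Then all in- and out-degrees are at most one, and a known vertex $v_0$ has an out-edge but no in-edge. Every other vertex that lacks an in-edge or an out-edge yields a solution.
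\end{lemma}

We call these other vertices \emph{endpoints}. Every cycle of the graph has length at least $T\ge4$.

\subsection{A Map without Approximate Fixed Points}

Let $e_v$ be the unit vectors of $\mathbb R^V$, and let $\|\cdot\|$ be the Euclidean norm. For $U\subseteq V$, let $\mathcal K(U)$ be the set of nonnegative vectors supported on $U$ with total mass at most one. The \emph{curve} is the union of the segments $[e_v,e_w]$ over all edges $v\to w$. For $x\in\mathcal K(V)$, define
\[
\theta(x)=\max\{\min(x_v,x_w):v\ne w\text{ nonadjacent}\},\qquad
r(x)_v=(x_v-\theta(x))_+,\qquad\rho(x)=\sum_vr(x)_v .
\]
The graph has no triangles, so $r(x)$ is supported on at most a vertex or an edge. On the curve, $\rho=1$.

Suppose now that $U$ contains $v_0$ and no endpoint, and let $x\in\mathcal K(U)$. If $\rho=\rho(x)>0$, then $y=r(x)/\rho$ lies on the curve. For $\sigma\in[-1,1]$, let $y\oplus\sigma$ be the point reached by moving $\sigma$ edge lengths forward along the curve, where backward motion stops at $e_{v_0}$. Set
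\[
f(x)=\begin{cases}
e_{v_0},&\rho\le1/4,\\
(2-4\rho)\,e_{v_0}+(4\rho-1)\,(y\oplus(-1)),&1/4\le\rho\le1/2,\\
y\oplus(8\rho-5),&1/2\le\rho\le3/4,\\
y\oplus1,&\rho\ge3/4 .
\end{cases}
\]

\begin{lemma}[Displacement]\label{lem:map}
On $\mathcal K(U)$, the map $F(x)=f(x)-x$ satisfies $\|F(x)\|\ge1/100$ and is $\Lambda$-Lipschitz for an absolute integer constant $\Lambda$.
\end{lemma}

Fix the absolute constants $\kappa=1/(10\Lambda)$, $\beta=(\kappa/100)^2$ and $k=6/\beta$, and put $g(x)=x+\kappa F(x)\in\mathcal K(V)$. Define
\[
\mathcal A(x;p,p')=\|p-g(p')\|^2+\|p'-g(p)\|^2-\|x-g(p)\|^2-\|x-g(p')\|^2\ \in[-4,4].
\]

\begin{lemma}[Advantage in One Round]\label{lem:round}
Let $p,p'$ be random vectors in $\mathcal K(U)$ with $\E\langle p,p'\rangle\le\langle\E p,\E p'\rangle+1/k$. There are at most $k$ vertices $w_i$, not necessarily distinct and each in or adjacent to $U$, such that $x=\frac1k\sum_ie_{w_i}$ satisfies $\E\mathcal A(x;p,p')\ge\beta$.
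\end{lemma}

The \emph{pattern} of a tuple of vertices records which entries are equal, which ordered pairs are edges, and which entries equal $v_0$. Let $v\in V$, and let $v_1,\dots,v_{k'}\in U$ with $k'\le k$. By the definition of $f$, the coordinate $g(\frac1k\sum_ie_{v_i})_v$ is a fixed rational-valued function $\Psi$ of the pattern of $(v,v_1,\dots,v_{k'})$. It vanishes if $v\ne v_0$ and $v$ is neither equal nor adjacent to any $v_i$. Extend $\Psi$ by zero to patterns that cannot occur in any such graph.

\subsection{Words, Views and Refutations}

Let $h$ be minimal with $h(h+1)/2\ge D$. Let $\F$ be a field whose size $t$ is a power of four with $4h\le t<16h$, so that $t=O(\sqrt n)$. Fix $I\subseteq\F$ with $|I|=h$. From now on, every polynomial has degree less than $h$ in each variable.

A \emph{word} is a pair $s=(\tau,\varphi)$ with $\tau\in\mathbb Z_T$ and $\varphi\in\F[X,Y]$. We call $\tau$ its \emph{counter}. Its transpose $s\tr$ exchanges $X$ and $Y$. We identify a vertex $(\tau,z)$ with the word whose polynomial is symmetric and takes the values $z$, padded with zeros, on the unordered pairs from $I$. A word that is not a vertex violates a \emph{constraint} on at most three values of $\varphi$ on $I\times I$: symmetry, membership in $\{0,1\}$, zero padding, or a constraint of $\Phi_\tau$.

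Let $E_\iota$ be the symmetric polynomial that encodes the unit vector at cell $\iota$. The word $(\tau,\varphi)$ has two \emph{forward shifts}, $(\tau+1,\varphi)$ and $(\tau+1,\varphi+E_{\iota(\tau)})$, and two \emph{backward shifts}, $(\tau-1,\varphi)$ and $(\tau-1,\varphi+E_{\iota(\tau-1)})$. For vertices, $v\to w$ holds exactly when $w$ is a forward shift of $v$, or equivalently when $v$ is a backward shift of $w$.

Place the expander of Theorem~\ref{thm:expander} on $\F$, with $\lambda$ to be chosen. Elements $\alpha\in\F$ also serve as \emph{seeds}. A \emph{view} at seed $\alpha$ is a counter together with univariate polynomials $(\psi_i)_{i\in\Gamma(\alpha)}$. The view \emph{of} $(\tau,\varphi)$ has counter $\tau$ and $\psi_i=\varphi(i,\cdot)$. Shifts act on arbitrary views in the evident way. Two views, at seeds $\alpha$ and $\alpha'$, \emph{agree} if their counters are equal and
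\[
\psi_i(i')=\psi'_{i'}(i)\qquad\text{for all }i\in\Gamma(\alpha),\ i'\in\Gamma(\alpha').
\]
In particular, views of $s$ and $s\tr$ always agree.

A \emph{refutation} consists of a counter, a constraint for that counter, and a polynomial $\chi_{i'}$ for each second coordinate $i'$ that occurs in the constraint, such that the values $\chi_{i'}(i)$ violate the constraint. It \emph{fits} a view at seed $\alpha$ with the same counter if $\chi_{i'}(i)=\psi_i(i')$ for all these $i'$ and all $i\in\Gamma(\alpha)$. A word that is not a vertex has a refutation that fits all its views: take $\chi_{i'}=\varphi(\cdot,i')$.

A measure on seeds, of total mass at most one, is \emph{$\zeta$-spread} if it gives mass at most $\zeta$ to $\{\alpha:\Gamma(\alpha)\subseteq A\}$ whenever $|A|\le0.99t$. Distinct polynomials coincide at fewer than $t/4$ points. Hence each of the following events, for a $\zeta$-spread seed $\alpha$, has mass at most $\zeta$:
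\begin{enumerate}[label=(S\arabic*),leftmargin=3em,itemsep=0pt]
\item two fixed distinct words have the same view at $\alpha$;
\item the view at $\alpha$ of a fixed word $s$ agrees with a fixed view that is not a view of $s\tr$;
\item a fixed refutation fits the view at $\alpha$ of a fixed vertex.
\end{enumerate}
The next lemma is a low-soundness agreement test, in the spirit of~\cite{IKW12}.

\begin{lemma}[Agreement]\label{lem:agree}
For every $\gamma>0$, the following holds for all sufficiently small $\zeta$, independently of $n$ and $\lambda$. Let $\mu,\nu$ be measures on views, of total mass at most one, whose seeds are $\zeta$-spread. If the agreeing pairs have $(\mu\times\nu)$-mass at least $\gamma$, then the views of some single word have $\nu$-mass at least $\gamma^2/8$.
\end{lemma}

\subsection{The Three-Player Contest}

Given a rational $\delta\in(0,1)$, set
\[
L=\lceil32\beta^{-2}\ln(10/\delta)\rceil,\qquad J=\lceil40kL/\delta\rceil,\qquad k_j=(2k+1)(5+2J)^{j-1}.
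\]

\paragraph{Actions.}
An action consists of the following data.
\begin{itemize}[itemsep=0pt]
\item A seed, and a \emph{guess set} of at most $\delta t/10$ seeds.
\item A \emph{table}. For each of $L$ rounds and each sequence of earlier signals (defined below), it specifies $k$ \emph{items} and, for each \emph{level} $j\in[J]$, a list of $k_j$ \emph{hints}. Every item and hint is either a view at the player's seed or a blank. A blank agrees with nothing.
\item A list of refutations, no longer than the number of hints in the table.
\end{itemize}

\paragraph{Signals.}
In each round the tables determine the current items and hints, and then a uniform level $j\in[J]$ is drawn. A player's \emph{signal} consists of $j$ and, for each item of each opponent, the position of her first level-$j$ hint that agrees with it, or the information that there is none. An item is \emph{read} if it agrees with a level-$j$ hint of some opponent.

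The number of possible signals depends only on $\delta$. So does the number $M$ of item and hint positions in a table. In particular, $M$ does not depend on $\lambda$.

\paragraph{Scores.}
Let $\omega$ be an item of player $a$. We assign a pattern to $\omega$ together with the read items of another player $b$. For a read item $\omega'$ of $b$, declare $\omega$ to be equal to $\omega'$, its successor, or its predecessor if $\omega$ agrees with $\omega'$, a forward shift of it, or a backward shift of it, respectively. Between two read items of $b$, use the same rules with identity of views in place of agreement. Declare an item to be $v_0$ if it is the view of $v_0$. Let $\Psi(\omega;b)$ be the value of $\Psi$ on this pattern, and put
\[
\pay(a,b)=\frac2k\sum_{\text{items }\omega\text{ of }a}\Psi(\omega;b)
-\frac1{k^2}\,\#\{\text{ordered pairs of positions holding identical nonblank items of }a\}.
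\]
The count includes the pairs that repeat a position. With players $a,b,c$, the score of $a$ in the round is
\[
\pay(a,b)+\pay(a,c)-\pay(b,c)-\pay(c,b).
\]
The three scores sum to zero.

\paragraph{The Loser.}
A player is \emph{caught} if her seed lies in an opponent's guess set, or if an opponent's refutation fits an item in her table. If anyone is caught, the caught player of least index loses. Otherwise a player with the lowest total score loses, with ties broken by index. A player who is not caught and has a positive total score therefore never loses.

\begin{proposition}[A Nearly Sure Response]\label{prop:response}
For every $\delta$, the following holds if $\lambda$ is a sufficiently small constant. Given mixed strategies of two players $b$ and $c$, one can compute a set $\mathcal D$ of $O_\delta(1)$ words, in time $2^{O(t\log t)}$ times a polynomial in the length of the strategies. If $\mathcal D$ contains no endpoint, then the third player has an action that loses with probability at most $\delta$ when $b$ and $c$ play independently.
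\end{proposition}

\subsection{From Three Players to \texorpdfstring{$m$}{m} Players}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Choose $\delta$ with $m^2\delta<1-2/m-\varepsilon$. Each player chooses one contest action for each triple that contains her. Her payoff is the probability, over independent draws of all the levels, that she loses none of her contests. An action has $O(t\log t)=O(\sqrt n\log n)$ bits, and each payoff is an average over constantly many sequences of levels. So the game can be written down in the stated time.

Every triple has a loser, so in every realization at most two players lose no contest. Hence $\sum_iu_i\le2$. Given an $\varepsilon$-approximate equilibrium, pick a player whose expected payoff is at most $2/m$. For each triple that contains her, apply Proposition~\ref{prop:response} to the other two players' marginal strategies for that triple. If none of the sets $\mathcal D$ contained an endpoint, she would have a deviation worth at least $1-m^2\delta>2/m+\varepsilon$, a contradiction. So we find an endpoint, and with it a solution.
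\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The upper bound is Theorem~\ref{thm:alg}. The games of Theorem~\ref{thm:hard} have $\log B=O(\sqrt n\log n)$. On them, time $B^{O(1)}$ is $2^{O(\sqrt n\log n)}$. For $\xi\in(0,1)$, time $B^{O((\log B)^{1-\xi})}$ is $2^{O(n^{1-\xi/2}\log^2n)}$.
\end{proof}

\section{Detailed Proofs for the Reduction}\label{sec:proofs}

\subsection{The Graph and the Map}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
We use Bennett's method of computing and uncomputing~\cite{Ben73}, with gates of fan-in two. The tape has $d$-bit registers $X$ and $Y$, a cell for each gate of $S$ and of $P$, and a dummy cell that is always zero. In each system $\Phi_\tau$, one register is \emph{free}. Every other cell is required either to be zero or to be a prescribed function of at most two cells, and these rules are acyclic. So a valid tape is determined by its free register. Initially $X$ is free and all other cells are zero. One period consists of the following phases, each performed one cell at a time.
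\begin{enumerate}[itemsep=0pt]
\item Fill in the gates of $S$ on input $X$, copy the outputs to $Y$, and fill in the gates of $P$ on input $Y$.
\item Take one step, at the dummy cell, to a new system. In it, $Y$ is free, the gates of $P$ are evaluated on $Y$, the register $X$ holds their outputs, and the gates of $S$ are evaluated on $X$.
\item Erase the gates of $S$, then $X$, then the gates of $P$, in reverse topological order.
\item Copy $Y$ to $X$. Then regard $X$ as the free register and erase $Y$.
\end{enumerate}
No step outside phase~2 touches the free register, so each such step is a bijection between valid tapes. In phase~2, the tape with free register $X=x$ has a successor exactly when $P(S(x))=x$. The tape with free register $Y=y$ has a predecessor exactly when $S(P(y))=y$. Let $v_0$ be the latter tape for $y=0$. Every endpoint then gives a solution.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:map}]
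In the maximum norm, $\theta$, $r$ and $\rho$ are Lipschitz with constants $1$, $2$ and $4$. The vector $r(x)$ has at most two nonzero entries, so $y$ is Lipschitz in the Euclidean norm on $\{\rho\ge1/4\}$. Two points of the curve at Euclidean distance less than $1/2$ lie on edges with a common vertex, and their distance along the curve is at most twice their Euclidean distance. Moving both by the same amount does not increase their distance along the curve. Hence each of the four formulas for $f$ is Lipschitz on its range, with an absolute constant. The formulas coincide where their ranges meet, and $\mathcal K(U)$ is convex. So $f$ and $F$ are Lipschitz.

Suppose that $\|f(x)-x\|_\infty\le\epsilon:=1/100$. If $f(x)$ lies on the curve, then $\rho(x)\ge1-4\epsilon$. This excludes the first and third cases. It also excludes the second case when $y$ lies on the closed edge leaving $v_0$, because then $f(x)=e_{v_0}$.

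In what remains, $\rho\ge1/4$. Write $y=(1-\sigma)e_v+\sigma e_w$ with $0\le\sigma<1$, where $v\to w$ in the fourth case and $w\to v$ in the second. In the second case, $v,w\ne v_0$. In both cases $f(x)_v=0$ and $f(x)_w\le1-\sigma$. Thus $\epsilon\ge x_v\ge\rho(1-\sigma)$, which gives $1-\sigma\le4\epsilon$. But then
\[
x_w-f(x)_w\ge(1-4\epsilon)/4-4\epsilon>\epsilon,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Put $\bar p=(\E p+\E p')/2$ and $W=\E\|p-\bar p\|^2+\E\|p'-\bar p\|^2$. The means of $p-\bar p$ and $p'-\bar p$ are opposite, so $\E\langle p-\bar p,p'-\bar p\rangle\le1/k$. Hence $\E\|p-p'\|^2\ge W-2/k$. By Lemma~\ref{lem:map} and $\kappa\Lambda=1/10$,
\begin{align*}
\|p-g(p')\|^2+\|p'-g(p)\|^2
&=2\|p-p'\|^2+2\kappa\langle p-p',F(p)-F(p')\rangle+\kappa^2\bigl(\|F(p)\|^2+\|F(p')\|^2\bigr)\\
&\ge1.8\|p-p'\|^2+2\beta .
\end{align*}
Draw $k$ independent vertices from the subprobability vector $g(\bar p)$, treating its missing mass as a blank, and form $x$ from them. Then $\E x=g(\bar p)$ and $\E\|x-g(\bar p)\|^2\le1/k$. Since $g$ is $1.1$-Lipschitz,
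\[
\E\bigl(\|x-g(p)\|^2+\|x-g(p')\|^2\bigr)\le1.21W+2/k .
\]
So $\E\mathcal A\ge2\beta-6/k=\beta$, and some outcome for $x$ attains this bound.
\end{proof}

\subsection{The Agreement Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:agree}]
Say that a polynomial $\psi$ is \emph{consistent at row $i$} with a view $\omega'=(\psi'_{i'})$ if $\psi(i')=\psi'_{i'}(i)$ for every index $i'$ of that view. Let $\mathcal L_i$ be the set of polynomials that are consistent at row $i$ with views of $\nu$-mass at least $\gamma/2$. Two distinct polynomials are both consistent with mass at most $\zeta$. If $\mathcal L_i$ had $N=\lceil4/\gamma\rceil$ members, inclusion--exclusion would give $1\ge2-N^2\zeta$. So $|\mathcal L_i|<N$.

Let $\mathcal L_i(\omega')$ consist of the members of $\mathcal L_i$ that are consistent with $\omega'$. Call $\omega'$ \emph{clean} if $|\mathcal L_i(\omega')|\le1$ for at least $0.99t$ rows. By Markov's inequality, the views that are not clean have $\nu$-mass at most $100N^2\zeta$.

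Call a view $\omega$ \emph{popular} if it agrees with views of $\nu$-mass at least $\gamma/2$. Its polynomials then satisfy $\psi_i\in\mathcal L_i$. The agreeing pairs with popular $\omega$ have mass at least $\gamma/2$. Hence the triples $(\omega,\omega',\omega'')$ in which $\omega$ is popular and agrees with both others have $(\mu\times\nu\times\nu)$-mass at least $\gamma^2/4$. In such a triple the counters are equal, and the index set of $\omega$ lies in
\[
A(\omega',\omega'')=\{i:\mathcal L_i(\omega')\cap\mathcal L_i(\omega'')\ne\varnothing\}.
\]
The triples with $|A(\omega',\omega'')|\le0.99t$ have mass at most $\zeta$. For small $\zeta$, we can therefore fix a clean $\omega'$ and a set $\Omega$ of views, of $\nu$-mass at least $\gamma^2/8$, such that every $\omega''\in\Omega$ has the counter of $\omega'$ and satisfies $|A(\omega',\omega'')|>0.99t$.

Choose $R_i\in\mathcal L_i(\omega')$, or put $R_i=0$ if this set is empty. Every polynomial $\psi''_{i'}$ of every $\omega''\in\Omega$ satisfies
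\begin{equation}\label{eq:columns}
\psi''_{i'}(i)=R_i(i')\qquad\text{for at least $0.98t$ rows }i.
\end{equation}
Since $\gamma^2/8>\zeta$, the views in $\Omega$ cover more than $0.99t$ indices $i'$. Take $C_{i'}$ from such a view, and put $C_{i'}=0$ for an uncovered index. Then $R_i(i')\ne C_{i'}(i)$ for at most a $0.03$ fraction of the pairs.

Apply Theorem~\ref{thm:ps} with $\delta=1/5$ and $d=h-1$. It gives a polynomial $Q$ with $Q(i,i')=R_i(i')$ for all but a $0.08$ fraction of the pairs. A row with $R_i\ne Q(i,\cdot)$ differs in at least $3t/4$ places, so there are fewer than $0.11t$ such rows. By~\eqref{eq:columns}, each $\psi''_{i'}$ coincides with $Q(\cdot,i')$ in at least $0.87t$ places, and hence equals it. So all views in $\Omega$ are views of the single word with polynomial $Q(Y,X)$ and the counter of $\omega'$.
\end{proof}

\subsection{Construction of the Response}

\begin{proof}[Proof of Proposition~\ref{prop:response}]
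We call the third player $a$, and we call $b$ and $c$ the opponents.

\medskip\noindent\emph{Step 1: Decoding the opponents' strategies.}
A seed is \emph{heavy} for an opponent if she uses it with probability greater than $20/(\delta t)$, and \emph{light} otherwise. There are at most $\delta t/10$ heavy seeds in total. Put $\zeta=2000\lambda^2/\delta$. By~\eqref{eq:hit}, each opponent's seed distribution, restricted to her light seeds, is $\zeta$-spread. So is the uniform distribution. All upper bounds required of $\zeta$ below depend only on $\delta$.

Put $\gamma=\delta/(100M^2)$ and $\gamma_1=\gamma^2/8$. A word is \emph{common} for an opponent if, with probability at least $\gamma_1$, her seed is light and her table contains a view of that word. Let $\mathcal D$ consist of $v_0$, the words that are common for $b$ or $c$, and their transposes.

Each opponent has fewer than $N=\lceil2M/\gamma_1\rceil$ common words. Indeed, given $N$ of them, a table contains views of at most $M$ unless two of these views coincide at its seed. By (S1), we would get $N\gamma_1\le M+N^3\zeta$, which is false for small $\zeta$.

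To compute $\mathcal D$, call a view \emph{frequent} for an opponent if it occurs in her table with probability at least $\gamma_1/2$, conditional on her using its seed. Each seed has at most $N$ frequent views. The light seeds at which the view of a given common word is frequent have probability at least $\gamma_1/2>\zeta$. Their neighborhoods therefore cover more than $0.99t$ rows, and these views determine the word. So we enumerate the at most $(N+1)^t$ ways to choose at most one frequent view per seed, interpolate, and test which of the resulting words are common.

A view is \emph{decoded to} $s$ if $s$ is the first word of $\mathcal D$, in a fixed order, of which it is the view. It is \emph{undecoded} if there is no such word. Let $\mathcal W$ consist of $\mathcal D$ and all shifts of its words. Give $a$ a uniformly random seed, and consider the following conditions.
\begin{enumerate}[label=(G\arabic*),leftmargin=3em,itemsep=1pt]
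\item No undecoded view in one opponent's table agrees with a view in the other's table, or with a shift of such a view.
\item At each of the three seeds, distinct words of $\mathcal W$ have distinct views.
\item If a view in an opponent's table, or a shift of it, agrees with the view of some $s\in\mathcal W$ at another player's seed, then it is a view of $s\tr$.
\end{enumerate}
There are at most $10M^2$ choices of opponent, positions and shift in (G1). For each choice, the probability that both seeds are light and the agreement occurs is less than $\gamma$. Otherwise Lemma~\ref{lem:agree}, with $\nu$ the law of the undecoded view restricted to light seeds, would show that some undecoded view is a view of a common word. Conditions (G2) and (G3) involve $O_\delta(1)$ events of types (S1) and (S2). So, for small $\zeta$,
\begin{equation}\label{eq:good}
\Pr[\text{both opponents' seeds are light and one of (G1)--(G3) fails}]\le\delta/5 .
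\end{equation}

\medskip\noindent\emph{Step 2: An ideal run.}
Assume that $\mathcal D$ contains no endpoint, and let $U=\mathcal D\cap V$. We define an \emph{ideal run}, in which the opponents use their actual random actions and $a$ handles words directly. In each round, as a function of the \emph{transcript} so far, $a$ chooses at most $k$ vertices as her items, and nested sets $H^1\subseteq\dots\subseteq H^{J+1}\subseteq\mathcal D$. Then the level $j$ is drawn. The transcript records $j$ and, for each item of an opponent, the word to which it is decoded, provided that this word lies in $H^j$. For all other items it records a dash.

The ideal signal of $b$ consists of $j$ and the following positions in her level-$j$ list; that of $c$ is symmetric.
\begin{itemize}[itemsep=0pt]
\item For an item $v$ of $a$: the first hint that is a view of $v$.
\item For an item of $c$ recorded as $s$: the first hint that is decoded to $s\tr$.
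\item For a blank of $a$, or an item of $c$ recorded as a dash: none.
\end{itemize}
By induction, each opponent's current items and hints are functions of her own action and the transcript. Given the levels, the event that a particular transcript occurs is thus the intersection of a condition on $b$'s action and a condition on $c$'s action. Consequently, \emph{the two actions are independent conditional on the transcript}.

We now specify $a$'s choices, with all probabilities conditional on the transcript of the earlier rounds. Let $H^1$ consist of $v_0$ and every word $s$ such that, for $b$ or for $c$, the expected fraction of her items decoded to $s$ exceeds $1/k$. Obtain $H^{j+1}$ from $H^j$ by adding
\begin{itemize}[itemsep=0pt]
\item all shifts of words of $H^j$ that lie in $\mathcal D$, and
\item every $s\in\mathcal D$ such that, for $b$ or for $c$, the level-$j$ list contains a hint decoded to $s\tr$ with probability greater than $1/J$.
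\end{itemize}
Then $|H^1|\le2k+1$ and $|H^{j+1}|\le5|H^j|+2Jk_j$, so $|H^j|\le k_j$.

Let $p_b\in\mathcal K(U)$ be $\frac1k\sum e_s$, summed over the items of $b$ whose recorded word $s$ is a vertex, and define $p_c$ likewise. Given $j$, these vectors are independent. Their means have the form $\bar p_b+\Delta_b^j$ and $\bar p_c+\Delta_c^j$, where $\bar p_b,\bar p_c$ are the parts supported on $H^1$ and do not depend on $j$. The vectors $\Delta^j_b,\Delta^j_c$ are nonnegative, with entries at most $1/k$ and total mass at most one. Therefore
\[
\E\langle p_b,p_c\rangle-\langle\E p_b,\E p_c\rangle
=\E_j\langle\Delta_b^j,\Delta_c^j\rangle-\langle\E_j\Delta_b^j,\E_j\Delta_c^j\rangle\le1/k .
\]
Let $a$'s items be the vertices given by Lemma~\ref{lem:round}, and let $x_a$ be their vector. These vertices lie in $\mathcal W$.

The quantity $\mathcal A_l=\mathcal A(x_a;p_b,p_c)$ of round $l$ is determined by the transcript through that round. It lies in $[-4,4]$ and has conditional mean at least $\beta$. The Azuma--Hoeffding inequality gives
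\begin{equation}\label{eq:azuma}
\Pr\Bigl[\sum_{l=1}^L\mathcal A_l\le0\Bigr]\le e^{-L\beta^2/32}\le\delta/10 .
\end{equation}

Call a round \emph{critical} if some item of an opponent is decoded to a word $s$ for which one of the following holds:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $s\in H^{j+1}\setminus H^j$;
\item $s\notin H^{j+1}$, and the other opponent's level-$j$ list has a hint decoded to $s\tr$.
\end{enumerate}
For a given item, (i) has probability at most $1/J$, because the sets are nested and $j$ is drawn after the items are fixed. Case (ii) has probability at most $1/J$, by conditional independence and the definition of $H^{j+1}$. Hence
\begin{equation}\label{eq:critical}
\Pr[\text{some round is critical}]\le4kL/J\le\delta/10 .
\end{equation}

\medskip\noindent\emph{Step 3: The actual action.}
Player $a$'s guess set consists of all heavy seeds. Her items are the views of the vertices chosen above, and her level-$j$ hints are the views of $s\tr$ for $s\in H^j$, padded with blanks. She interprets a signal as a transcript entry by translating positions into words of $H^j$. At histories that correspond to no transcript of positive probability, she uses blanks. For each word that is not a vertex and occurs in some $H^J$, she includes a refutation that fits all its views.

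Her seed lies in an opponent's guess set with probability at most $\delta/5$. By (S3), an opponent's refutation fits one of her items with probability $O_\delta(\zeta)\le\delta/10$. Exclude these two events and those in~\eqref{eq:good}--\eqref{eq:critical}, using the same levels in the actual and ideal runs. The excluded events have total probability less than $\delta$. We show that $a$ does not lose outside them. She is not caught. If an opponent's seed is heavy, that opponent is caught and we are done. So we may assume (G1)--(G3).

\emph{The signals are the ideal ones.} We argue by induction on the round. By (G2) and (G3), an opponent's item agrees with $a$'s hint for $s$ exactly when it is decoded to $s$. Also, an opponent's hint agrees with $a$'s item $v$ exactly when it is a view of $v$, since $v=v\tr$. Next, suppose that a level-$j$ hint of one opponent agrees with an item of the other. By (G1), the item is decoded to some $s$. By (G2) and (G3), the hint is decoded to $s\tr$. The round is not critical, so $s\in H^j$. Conversely, views of $s$ and $s\tr$ always agree. So all three signals equal the ideal ones, and the read items of $b$ and $c$ are exactly the recorded ones.

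\emph{The score is at least $\mathcal A_l$.} If a recorded word is not a vertex, its owner is caught by a refutation of $a$, and we are done. So assume that all recorded words are vertices. By (G2) and (G3), every pattern formed by the read items of $b$ together with an item of $a$, or with a read item of $c$, is the true pattern of the underlying vertices.

Consider an unread item $\omega$ of $c$. It is not the view of $v_0$, because $v_0\in H^1$. Suppose that it agreed with a read item of $b$ or with a shift of one. By (G1)--(G3), it would be decoded to a word of $H^j$ or to a shift of such a word, since vertices and their shifts are symmetric. This word would lie in $H^{j+1}$. As the round is not critical, it would lie in $H^j$, and $\omega$ would be read. So there is no such agreement, and $\Psi(\omega;b)=0$. It follows that
\[
\pay(a,b)=2\langle x_a,g(p_b)\rangle-\|x_a\|^2,\qquad
\pay(c,b)\le2\langle p_c,g(p_b)\rangle-\|p_c\|^2 ,
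\]
where the inequality arises because unread items can only increase the count of identical pairs. The same relations hold with $b$ and $c$ exchanged. Expanding the squares in $\mathcal A$ shows that $a$'s score in round $l$ is at least $\mathcal A_l$. Her total score is therefore positive, and she does not lose.

We have bounded her probability of losing by $\delta$ on average over her seed. Some fixed seed attains this bound.
\end{proof}

\section{Conclusion}

Unless \EOL\ can be solved in time $2^{O(\sqrt n\log n)}$, the best polynomial-time error for $m$-player games is $1-2/m+O(1/m^2)$. LP duality protects a response against one further move, which accounts for the coefficient $2$. The three-player contest shows that no efficient method can guarantee a larger coefficient. We have not determined $\varepsilon_m$ exactly for any fixed $m$; for three players, it lies between $1/3$ and $1/2$ under the same assumption. It is also open whether the lower bound $1-2/m$ follows merely from the absence of a polynomial-time approximation scheme for bimatrix games.

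\section*{AI Methodology}
The results and text of this paper were produced by an AI model. The proofs have not been formally verified.

\end{document}
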